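\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loops}{\operatorname{loops}}
\newcommand{\back}{\operatorname{back}}
\newcommand{\fwd}{\operatorname{fwd}}

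\begin{document}

\title[Hirota equations and geometry]{Hirota equations and the geometry of
torsion-free sheaves on toric Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a convex lattice polygon we attach generating series of rank one
torsion-free sheaves on the corresponding toric Calabi--Yau threefold. They are
Fourier transforms of the refined topological string partition function. By
reading the weight multiplicities of Ext complexes as turning numbers of plane
curves, we prove that these series satisfy quantum Hirota equations. It follows
that they give the general formal solution of the deautonomized cluster
integrable system of the polygon, and of its quantization. This was conjectured
by Bershtein, Gavrylenko and Marshakov.
\end{abstract}

\maketitle

\section*{Introduction}

The boson-fermion correspondence \cite{Fre81} does two things. It identifies two
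Fock spaces, and it converts the Pl\"ucker relations into the bilinear equations
of Hirota. The second is the reason that vertex operators solve integrable
systems (see \cite{MJD00}).

The first has a well developed geometric form, going back to Nakajima
\cite{Nak99} and Grojnowski \cite{Gro96}. Following work of Carlsson and Okounkov
\cite{CO12}, Licata and Savage \cite{LS10} obtained both bosons and fermions from
Ext bundles on products of moduli spaces $\M(r,n)$ of framed sheaves on
$\mathbb{P}^2$. They take one copy $\M_{\mathbf c}(r,n)$ for each charge
$\mathbf c\in\Z^r$, with the torus action shifted by $\mathbf c$, and they recognize
the fermions by locating the zero weights of Ext. Their torus acts on the plane
with opposite weights, and they anticipate an extension to K-theory. A sum of
equivariant integrals over all the $\M_{\mathbf c}(r,n)$ is a dual partition
function in the sense of Nekrasov and Okounkov \cite{NO06}. Gamayun, Iorgov and
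Lisovyy \cite{GIL12} discovered that in rank two such sums are Painlev\'e tau
functions.

Bershtein, Gavrylenko and Marshakov \cite{BGM18,BGM19} proposed that the
K-theoretic version of this discovery is part of a general law. A convex lattice
polygon determines a cluster integrable system \cite{GK13,FM16}, whose discrete
flows deform to nonlinear $q$-difference equations. It also determines a toric
Calabi--Yau threefold. They conjectured that these equations are solved by the
Fourier transform of the topological string partition function of the threefold,
and that the quantized equations are solved by the refined partition function.
For the threefolds that come from framed sheaves, refining means dropping the
condition that the weights on the plane be opposite.

The unrefined conjecture has been proved for several $q$-Painlev\'e equations
\cite{JNS17,MN19,BS19}, and the refined one for rank two without matter
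\cite{Shc21}. Further cases and evidence appear in \cite{BDT21,Sem22}. As far as we
know, both versions have remained open for a general polygon. The refined version
has the added difficulty that the free fermion description is no longer
available.

Here we prove both versions for every polygon. We define series $\tau(n)$, indexed
by charges at infinity, as sums over torus-fixed rank one torsion-free sheaves on
the threefold. They lie in a completed quantum torus with parameter $y$, and $y=1$
is the unrefined case. Theorem~\ref{thm:hirota} states that they satisfy
\[
 \tau_{ik}*\tau_{jl}=y^{1/2}\,\tau_{il}*\tau_{jk}+y^{-1/2}\,\tau_{ij}*\tau_{kl},
\]
where $\tau_{ij}$ is the series with the $i$th and $j$th charges raised by one and
$*$ is the product normalized by an explicit power of $y$.
Theorem~\ref{thm:cluster} states that ratios of these series solve the quantum
cluster system and are algebraically independent, so that the solution is the
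general one. The conjecture does not prescribe the monomial prefactors in the
Fourier transform for a general polygon, and supplying them is part of the result.
Our solutions are formal series, and we make no claim about convergence.

As in \cite{LS10}, the proof rests on a combinatorial description of the zero
weights of Ext. Two sheaves determine a family of plane curves, and the
multiplicity of the zero weight turns out to be minus their turning number. At
$y=1$ only the curves are needed, and the argument is Kuo's condensation
\cite{Kuo04}. Condensation was applied to the octahedron recurrence in
\cite{Spe07} and to the topological vertex in \cite{JWY21}. The unrefined bilinear
equation is also close to the fermionic description of the vertex
\cite{ADKMV06,WYZ}. For general $y$ we translate one sheaf past the other and
reverse the closed curves at each step. This is a combinatorial counterpart of the
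independence of framing parameters in higher rank Donaldson--Thomas theory
\cite{NO16,FMR21}. Our condition for quasi-commutation is a periodic form of the
weak separation of \cite{LZ98}. Cluster transformations were related to crystal
models in other stability chambers in \cite{EF12}.

Section~\ref{sec:cluster} recalls the cluster systems, and
Section~\ref{sec:sheaves} describes the sheaves and their Ext characters. The tau
functions are defined and the main theorems are stated in Section~\ref{sec:tau}.
The proofs occupy Sections~\ref{sec:proof-hirota} and~\ref{sec:proof-cluster}. In
Section~\ref{sec:framed} we return to framed sheaves and list some open questions.

\section{Cluster integrable systems}\label{sec:cluster}

\subsection{Polygons and charges}

Fix a convex lattice polygon $\Delta\subset\R^2$ of area $F/2>0$, and let
$M=\operatorname{Hom}(\Z^2,\Z)$. Let $a_1,\dots,a_N$ be the lattice points on the
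boundary of $\Delta$ in counterclockwise order, with $a_{N+1}=a_1$. The segment
$[a_i,a_{i+1}]$ is called \emph{leg $i$}. Its \emph{direction} is its primitive
inward normal $v_i\in M$.

Fix a linear function $\ell\colon M_\R\to\R$ that is injective on $M$. Let
$\theta\ne0$ be a vector in $\ker\ell$ with the half-plane $\ell>0$ on its left. We
choose $a_1$ so that a ray turning counterclockwise from $\theta$ meets
$v_1,\dots,v_N$ in this order. In particular $a_1$ is a corner of $\Delta$.

A \emph{charge} is an element of $\sN=\{n\in\Z^N\mid\sum n_i=0\}$. We write $1_i$
for the standard basis of $\Z^N$. An integer function $h$ on the boundary points
has a charge $\partial h$, given by $(\partial h)_i=h(a_{i+1})-h(a_i)$. This applies
in particular to $u\in M$. For $m\in\sN$, let $G_m$ be the function with
$\partial G_m=m$ and $G_m(a_1)=0$.

We say that $m$ is \emph{separated} if its non-zero entries, read cyclically,
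change sign at most twice. Equivalently, each set $\{G_m\ge c\}$ is a cyclic
interval. We say that $m$ is \emph{admissible} if $m+\partial u$ is separated for
all but finitely many $u\in M$.

\subsection{Minimal graphs}

Let $\cG$ be a minimal bipartite graph on the torus with Newton polygon $\Delta$
\cite{GK13}. Such graphs are also called consistent dimer models \cite{IU11}. The
graph has $F$ faces. Label its zigzag paths by the legs, so that the $i$th has
homology class $a_{i+1}-a_i$. Lift $\cG$ to the plane. The letters $f,g$ will denote
faces of the lift, and $\bar f,\bar g$ their images on the torus.

Counting crossings with the zigzag paths, with signs, defines the \emph{discrete
Abel map} $f\mapsto d(f)\in\sN$ \cite{Foc15}. It is unique up to an additive
constant. The intersection form identifies the deck group with $M$ in such a way
that $d(f+u)=d(f)+\partial u$. We use the following known facts. Parts (a) and (b)
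follow from the cyclic ordering of the zigzag paths at each vertex
\cite{Gul08,IU11,GK13,Foc15}. For (c), see \cite{Bro12,Dav11,Boc12a}.

\begin{proposition}\label{prop:dimer}
The dual graph of the lift can be oriented so that the arrows around each vertex of
$\cG$ form a cycle and the following hold.
\begin{enumerate}
\item[(a)] Each arrow $x\colon f\to f'$ satisfies $d(f')-d(f)=\partial\phi_x$, where
$\phi_x$ is the indicator function of a cyclic interval of boundary points. Around
each vertex, $\sum\phi_x=1$. For each $f$ and $i$, the numbers $d(f')_i$ over the
arrows $f\to f'$ and over the arrows $f'\to f$ form the same multiset. Zigzag paths
with the same homology class are disjoint.
\item[(b)] If $f$ is a quadrilateral, there are legs $i,j,k,l$ in cyclic order, with
distinct directions, and $n\in\Z^N$ such that $d(f)=n+1_i+1_k$. The arrows leaving $f$
end at faces labelled $n+1_i+1_j$ and $n+1_k+1_l$. The arrows entering $f$ start at
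faces labelled $n+1_i+1_l$ and $n+1_j+1_k$. None of these four faces is a translate
of $f$. The square move at $\bar f$ replaces $d(f)$ by $n+1_j+1_l$, does the same to
the translates of $f$, and changes no other label.
\item[(c)] Let $\cA(g,f)$ be the span of the paths from $g$ to $f$ modulo the Jacobi
relations. Summing $\phi_x$ along paths identifies a basis of $\cA(g,f)$ with the set
of functions $\phi$ that satisfy $\partial\phi=d(f)-d(g)$ and are non-negative at the
corners of $\Delta$. The module $\bigoplus_u\cA(g,f+u)$ over the toric ring of the
cone on $\Delta$ is Cohen--Macaulay. The standard complex
\[
0\to\cA(g,f)\to\bigoplus_{f\to f'}\cA(g,f')\to\bigoplus_{f'\to f}\cA(g,f')
\to\cA(g,f)\to\C^{\delta_{fg}}\to0
\]
is exact.
\end{enumerate}
\end{proposition}

Let $\eps_{ff'}$ be the number of arrows $f\to f'$ minus the number of arrows
$f'\to f$. Define $\eps_{\bar f\bar g}$ in the same way on the torus.

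\begin{lemma}\label{lem:dimer}
For all $f$ and $g$, the charge $d(g)-d(f)$ is separated. For each $f$ there is a
constant $c_f$ such that
\[
 \sum_{f'}\eps_{ff'}\max G_{d(g)-d(f')}=c_f-\delta_{fg}\quad\text{for all }g.
\]
\end{lemma}

\begin{proof}
Let $m=d(f)-d(g)$. The lifted zigzag paths of a given homology class are disjoint
and run in the same direction. Hence those that separate $f$ from $g$ all have $f$
on the same side, and $G_m$ is monotone along each side of $\Delta$. The module in
(c) is spanned by the integral affine functions $\mu$ with $\mu+G_m\ge0$ at the
corners. Such a module is Cohen--Macaulay only if, for every $\mu$, the corners at
which $\mu+G_m\ge0$ form a cyclic interval \cite{Boc12b}. Taking $\mu$ constant shows
that $m$ is separated.

Grade paths by $\phi(a_1)$. The Poincar\'e series of $\cA(g,f)$ is $t^{D(f)}/(1-t)$,
where $D(f)=\max G_{d(g)-d(f)}$. The potential has degree one, so exactness gives
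\[
 (1-t)t^{D(f)}-\sum_{x\colon f'\to f}t^{D(f')+\phi_x(a_1)}
 +\sum_{x\colon f\to f'}t^{D(f')+1-\phi_x(a_1)}=(1-t)\delta_{fg}.
\]
Differentiating at $t=1$ gives the formula.
\end{proof}

\subsection{Deautonomization and quantization}

We work over the fraction field of the ring spanned by the rational powers of a
variable $y$. Invertible elements $a,b$ \emph{quasi-commute} if $ab=y^{2c}ba$ for
some $c\in\Q$. In that case we put $a*b=y^{-c}ab$. On a group of pairwise
quasi-commuting elements, the product $*$ is commutative and associative. We write
$\prod^*$ for iterated products.

The \emph{quantum cluster system} of $\Delta$ has one variable $X_{\bar f}$ for each
face of $\cG$, subject to
\begin{equation}\label{eq:X-relations}
 X_{\bar f}X_{\bar g}=y^{2\eps_{\bar g\bar f}}X_{\bar g}X_{\bar f},\qquad
 \prod\nolimits^*_{\bar f}X_{\bar f}=q .
\end{equation}
If $aX_{\bar f}=y^{2e}X_{\bar f}a$ with $e\in\Z$, put
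\[
 E_{\bar f}(a)=a\prod_{j=1}^{e}(1+y^{1-2j}X_{\bar f}),
\]
where for $e<0$ the product means $\prod_{j=e+1}^0(1+y^{1-2j}X_{\bar f})^{-1}$. The
map $E_{\bar f}$ is multiplicative. It is conjugation by the quantum dilogarithm
\cite{FG09}. The square move at a quadrilateral $\bar f$ acts by
\begin{equation}\label{eq:mutation}
 X'_{\bar f}=X_{\bar f}^{-1},\qquad
 X'_{\bar g}=E_{\bar f}\big(X_{\bar g}*X_{\bar f}^{\,p}\big)\quad(\bar g\neq\bar f),
\end{equation}
where $p$ is the number of arrows $\bar g\to\bar f$. Inserting or removing a bivalent
vertex changes neither the variables nor the Abel map.

A \emph{discrete flow} is a sequence of moves and isotopies that returns the
labelled graph to itself. It shifts the Abel map by a constant $t\in\sN$. For
$y=q=1$ these flows are the discrete symmetries of the integrable system of
\cite{GK13}, and they are solved by theta functions \cite{Foc15}. For $y=1$ and
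arbitrary $q$ they form the \emph{deautonomized} system of \cite{BGM18}. When $\Delta$
has one interior point, they are $q$-Painlev\'e equations.

\section{Torsion-free sheaves on toric threefolds}\label{sec:sheaves}

\subsection{The sets $\cC(n)$}

Choose a regular unimodular triangulation of $\Delta$. The cone over it defines a
smooth toric Calabi--Yau threefold $Y$. Fix an ample equivariant line bundle $H$ on
$Y$. Lattice points $a\in\Delta$ correspond to divisors $D_a$, inner edges $[a,b]$ to
compact curves $C_{ab}$, and the $F$ triangles to fixed points. Characters of the
dense torus are integral affine functions on the plane. The subtorus $T$ that
preserves the volume form has character lattice $M$, and restricting a character to
$T$ means taking its linear part. We write $z^u$ for $u\in M$ viewed as a character.

For $h\colon\Delta\cap\Z^2\to\Z$, let $\cL_h=\cO(-\sum h(a)D_a)$. As a
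$T$-equivariant bundle it depends only on $h$ modulo constants. For $n\in\sN$, let
$\cC(n)$ be the set of $T$-equivariant sheaves
\[
 I=\mathcal I_C\otimes\cL_h,\qquad \partial h=n,
\]
where $C$ is a compact subscheme of dimension at most one that is invariant under
the dense torus. The values of $h$ at interior points are unrestricted. Twisting by
$z^u$ is a bijection $\cC(n)\to\cC(n+\partial u)$.

Let $\sigma$ be a triangle with vertices $b_1,b_2,b_3$ in counterclockwise order.
Identify affine functions with $\Z^3$ through their values at the $b_i$. The standard
basis of $\Z^3$ maps to vectors $e_1,e_2,e_3\in M$. These are the inward normals of
$\sigma$, and they sum to zero. Put $z_i=z^{e_i}$. The monomial sections of $I$ on the
chart of $\sigma$ form a subset $I_\sigma\subset\Z^3$ that is stable under adding basis
vectors. It is obtained from the orthant with corner $(h(b_1),h(b_2),h(b_3))$ by
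removing a three-dimensional partition, which may be infinite along the axes.

\subsection{Ext characters and the bilinear form}

Let $K=K_T(Y)$, and let $\gamma_\sigma\in\Z[M]$ be the restriction of $\gamma\in K$ to
the fixed point $\sigma$. The character of the Ext complex is the rational function
\[
 \chi(\gamma,\gamma')=\sum_\sigma\chi_\sigma(\gamma,\gamma'),\qquad
 \chi_\sigma(\gamma,\gamma')=
 \frac{\overline{\gamma_\sigma}\,\gamma'_\sigma}{(1-z_1)(1-z_2)(1-z_3)},
\]
where the bar inverts characters. Since $z_1z_2z_3=1$, we have
$\chi_\sigma(\gamma',\gamma)=-\overline{\chi_\sigma(\gamma,\gamma')}$.

If leg $i$ is a side of $\sigma$, let $\gamma|_i$ be the image of $\gamma_\sigma$ in
$\Z[M]/(1-z^{v_i})$. We identify this ring with $\Z[t^{\pm1}]$ by
$z^u\mapsto t^{(\partial u)_i}$. Then $[I]|_i=t^{n_i}$ for $I\in\cC(n)$. Call $\gamma$
\emph{compact} if $\gamma|_i=0$ for all $i$. For example, the difference of two
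sheaves of the same charge is compact.

\begin{lemma}\label{lem:compact}
If $\gamma$ or $\gamma'$ is compact, then $\chi(\gamma,\gamma')\in\Z[M]$.
\end{lemma}

\begin{proof}
The only possible poles are simple poles along the divisors $z^e=1$, with $e$ normal
to an edge. On an inner edge, the two adjacent numerators agree modulo $1-z^e$, and
so do the remaining factors of the denominators. The two poles cancel, because
$(1-z^e)^{-1}+(1-z^{-e})^{-1}=1$. On a leg, the numerator vanishes modulo $1-z^e$.
\end{proof}

Fix $\epsilon\in\Z^2$ not parallel to any edge. For a rational function $R$, let $L(R)$
be the constant term of its Laurent expansion in $s$ after the substitution
$z^u=\exp(s\,u(\epsilon))$. On $\Z[M]$ this is evaluation at $z=1$. The form
\[
 \langle\gamma,\gamma'\rangle=L(\chi(\gamma,\gamma'))\in\Q
\]
is antisymmetric, and it extends the Euler form of compactly supported sheaves. Let
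$\Gamma$ be the quotient of $K$ by its radical. This group is torsion-free. Let
$\Gamma_c\subset\Gamma$ be the image of the compact classes. By
Lemma~\ref{lem:compact},
\begin{equation}\label{eq:twist}
 z^u\gamma=\gamma\ \text{ in }\Gamma,\qquad
 \langle\gamma,z^u\gamma'\rangle=\langle\gamma,\gamma'\rangle
 \qquad\text{if $\gamma$ is compact}.
\end{equation}
Thus the pairing with a compact class factors through the non-equivariant group
$K(Y)$, which has rank $F$. Hence $\Gamma_c$ has rank at most $F$.

\subsection{The refined partition function}

An \emph{$\ell$-series} is a formal sum $R=\sum_uc_uz^u$ that has only finitely many
terms with $\ell(u)$ below any given bound. We put $R_{<0}=\sum_{\ell(u)<0}c_u$. Every
Ext character is expanded as an $\ell$-series. The \emph{index} of
$I=\mathcal I_C\otimes\cL_h$ is
\[
 \nu(I)=\chi(I,I)_{<0}-\chi(\cO,\cO)_{<0}.
\]
It is the number of weights with $\ell>0$ in the virtual tangent space at $C$, counted
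with signs, and it depends only on $C$. Put
\[
 Z_Y(p,Q)=\sum_C y^{\nu(\mathcal I_C)}\,p^{\chi(\cO_C)}\,Q^{[C]} .
\]
This is the \emph{refined topological string partition function} in the form given
by Nekrasov and Okounkov \cite{NO16} (see also \cite{Arb21}). Their slope is our
$\ell$, and their $-\kappa^{1/2}$ is our $y$. The refined vertex of \cite{IKV09} arises
when $\ker\ell$ approaches the direction of a preferred curve. At $y=1$ we obtain the
unrefined partition function, up to changes of sign in $p$ and $Q$ \cite{MNOP06}.

\section{Geometric tau functions}\label{sec:tau}

\subsection{A quantum torus}

Define homomorphisms $\deg_1,\deg_2\colon\Gamma\to\Q$ by expanding the polynomial
\[
 \langle H^{-t},\gamma\rangle=-\deg_2\gamma-t\deg_1\gamma+O(t^2).
\]
Choose a total order on the group $\Gamma$ that refines the lexicographic order of
$(\deg_1,\deg_2)$. Let $\D$ be the Mal'cev--Neumann skew field of series
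$\sum c_\gamma\sx^\gamma$ with well-ordered support, where
\[
 \sx^\gamma\sx^{\gamma'}=y^{\langle\gamma,\gamma'\rangle}\sx^{\gamma+\gamma'} .
\]
The \emph{leading class} of a non-zero series is the least element of its support.

\begin{lemma}\label{lem:order}
The classes of the sheaves in $\cC(n)$ form a well-ordered subset of $\Gamma$, and
each class occurs finitely often.
\end{lemma}

\begin{proof}
In $T$-equivariant cohomology $\sum_aD_a=0$, so that
\[
 c_1(\cL_h)^2=-\sum_{\text{edges }[a,b]}(h(a)-h(b))^2D_aD_b .
\]
The legs contribute terms that depend only on $n$. By equivariant Riemann--Roch,
\[
 \deg_1[\mathcal I_C\otimes\cL_h]=\text{const}+H\cdot C
 +\frac12\sum_{\text{inner edges }[a,b]}(H\cdot C_{ab})\,(h(a)-h(b))^2 .
\]
A bound on $\deg_1$ therefore leaves finitely many choices for $h$ modulo constants,
and for the cross-sections of $C$ along the curves $C_{ab}$. Given these, $C$ is
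obtained from a smallest subscheme by adding boxes. Each box raises $\deg_2$ by one.
\end{proof}

\begin{definition}
The \emph{geometric tau function} of charge $n$ is
\[
 \tau(n)=\sum_{I\in\cC(n)}y^{\nu(I)}\,\sx^{[I]}\ \in\D .
\]
\end{definition}

The class in $\Gamma$ of a compactly supported sheaf $\mathcal E$ of dimension at most
one depends only on its Euler characteristic and its curve class $\alpha$. We may
thus write $\sx^{-[\mathcal E]}=q^{\chi(\mathcal E)}Q^{\alpha}$, with
$q=\sx^{-[\cO_{\mathrm{pt}}]}$. These monomials commute with one another. Since
$[I]=[\cL_h]-[\cO_C\otimes\cL_h]$ and
$\langle\cL_h,\cO_C\otimes\cL_h\rangle=\chi(\cO_C)$, we have
\begin{equation}\label{eq:fourier}
 \tau(n)=\sum_{\partial h=n}\sx^{[\cL_h]}\,Z_Y\big(yq,\ Qq^{\cL_h}\big),\qquad
 (Qq^{\cL})^{\alpha}=Q^{\alpha}q^{\cL\cdot\alpha},
\end{equation}
where $h$ is taken modulo constants.

\begin{remark}
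Formula \eqref{eq:fourier} is the Fourier transform of the conjecture. By
Riemann--Roch, as the interior values of $h$ vary, $\sx^{[\cL_h]}$ changes by a
product of three factors. The first is a monomial with exponents linear in $h$ in
new variables, one for each compact divisor. These are the Fourier variables. The
other two are a power of $Q$ with quadratic exponent and a power of $q$ with cubic
exponent, and they make up the classical part of the partition function. Such sums
over line bundles also appear in \cite{INOV08}.
\end{remark}

\subsection{Quantum Hirota equations}

\begin{theorem}\label{thm:hirota}
There is an odd $\Q$-valued function $\Lambda$ on admissible charges, given by
\eqref{eq:Lambda} below, with the following properties.
\begin{enumerate}
\item[(a)] If $n'-n+\partial u$ is separated for all $u\in M$, then
\[
 \tau(n)\tau(n')=y^{2\Lambda(n'-n)}\tau(n')\tau(n).
\]
\item[(b)] Let $i<j<k<l$ be legs with distinct directions, and let $n\in\Z^N$ have sum
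$-2$. Write $\tau_{ij}=\tau(n+1_i+1_j)$ and $m=1_j+1_l-1_i-1_k$. Then the six series
$\tau_{ij},\dots,\tau_{kl}$ quasi-commute in pairs, except possibly for the pair
$\tau_{ik},\tau_{jl}$, and
\begin{align*}
 y^{-\Lambda(m)}\tau_{ik}\tau_{jl}&=y^{1/2}\,\tau_{il}*\tau_{jk}+y^{-1/2}\,\tau_{ij}*\tau_{kl},\\
 y^{\Lambda(m)}\tau_{jl}\tau_{ik}&=y^{-1/2}\,\tau_{il}*\tau_{jk}+y^{1/2}\,\tau_{ij}*\tau_{kl}.
\end{align*}
\item[(c)] For $u\in M$, the class $\gamma_u(n)=(z^u-1)[I]\in\Gamma$ is the same for
all $I\in\cC(n)$. The monomial $\sx^{\gamma_u(n)}$ quasi-commutes with every tau
function, and
\[
 \tau(n+\partial u)=\sx^{\gamma_u(n)}*\tau(n).
\]
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:proof-hirota}. A cyclic shift of $(i,j,k,l)$
exchanges the two equations in (b), so (b) holds for any four legs in cyclic order
with distinct directions.

\begin{remark}
The equations can be written in commuting variables. Expanding
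$\langle I,J\rangle$ shows that $\tau(n)\tau(n')$ is the sum, over the line bundles
$\cL\in\cC(n)$ and $\cL'\in\cC(n')$, of
\[
 y^{\langle\cL,\cL'\rangle}\,\sx^{[\cL]+[\cL']}*
 \Big(Z_Y\big(qy,\,Qq^{\cL}y^{\cL-\cL'}\big)\,
 Z_Y\big(q/y,\,Qq^{\cL'}y^{\cL-\cL'}\big)\Big),
\]
with $*$ applied term by term. Relations of this shape are known as
$\C^2/\Z_2$ blowup equations \cite{BGM18,Shc21}. They differ from the equations for the
blowup of $\C^2$, for which see \cite{Zha26}.

For example, for the resolved conifold
$Z_Y(p,Q)/Z_Y(p,0)=1+Q\,\zeta(p)+O(Q^2)$, with $\zeta(p)=p/((1-py)(1-p/y))$. To first
order in $Q$, Theorem~\ref{thm:hirota}(b) is the identity
\[
 y^{-2}\zeta(qy)+q^2y^{-2}\zeta(q/y)=q\,\zeta(qy)+q\,\zeta(q/y)+q/y .
\]
\end{remark}

\subsection{The solution of the cluster system}

Let $\cG$ be a minimal graph with Newton polygon $\Delta$, with any labelling of its
zigzag paths and any Abel map $d$. Put $\tau_f=\tau(d(f))$. By Lemma~\ref{lem:dimer}
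and Theorem~\ref{thm:hirota}(a), these series quasi-commute in pairs. Define
\[
 X_f(d)=\prod\nolimits^*_{f'}\tau_{f'}^{\,\eps_{ff'}}\ \in\D .
\]

\begin{theorem}\label{thm:cluster}
For every convex lattice polygon the following hold, both for the variable $y$ and
at $y=1$.
\begin{enumerate}
\item[(a)] The series $X_f(d)$ depends only on $\bar f$, and these series satisfy
\eqref{eq:X-relations}.
\item[(b)] If a square move takes $(\cG,d)$ to $(\cG',d')$, then the $X_f(d')$ are
obtained from the $X_f(d)$ by \eqref{eq:mutation}.
\item[(c)] The Laurent monomials in the $F$ series $X_{\bar f}(d)$ are linearly
independent.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:proof-cluster}.

\begin{corollary}\label{cor:BGM}
The Fourier transform \eqref{eq:fourier} gives the general formal solution of the
quantum cluster system of $\Delta$, and at $y=1$ of the deautonomized system. A
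discrete flow with shift $t$ sends $X_f(d)$ to $X_f(d+t)$. On the tau functions it is
the substitution $\sx^\gamma\mapsto\sx^{\gamma\otimes\cL}$, for any line bundle
$\cL\in\cC(t)$. This substitution fixes $q$ and sends $Q$ to $Qq^{\cL}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:cluster}(b) to each move of the flow. Tensoring with $\cL$ is a
bijection $\cC(n)\to\cC(n+t)$ that preserves $\nu$ and the bilinear form. The solution
is general because, by Theorem~\ref{thm:cluster}(c), its initial values satisfy no
relations other than \eqref{eq:X-relations}.
\end{proof}

\section{Proof of Theorem~\ref{thm:hirota}}\label{sec:proof-hirota}

\subsection{Notation}

We first recall the description of $\cC(n)$ by lozenge tilings. Fix a triangle
$\sigma$, and let $\{i,j,k\}=\{1,2,3\}$. The segments $[u-e_i,u]$, $u\in M$, are called
\emph{bonds of type $i$}, and we orient them along $e_i$. The bonds cut $M_\R$ into
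triangular \emph{cells}. A cell is \emph{black} if it lies to the left of its bonds,
and \emph{white} otherwise.

For $I\in\cC(n)$, consider the points of $I_\sigma$ that leave $I_\sigma$ when the
$i$th basis vector is subtracted. Let $A_i(I)=\sum z^u$ be the sum over their images
$u\in M$. Then
\begin{equation}\label{eq:A}
 [I]_\sigma=(1-z_j)(1-z_k)A_i(I).
\end{equation}
We call $[u-e_i,u]$ an \emph{$I$-bond} if $z^u$ occurs in $A_i(I)$. The $I$-bonds are
the short diagonals of the lozenges obtained by projecting the boundary of
$I_\sigma+\R^3_{\ge0}$. Every cell therefore has exactly one $I$-bond.

Inside the sector spanned by $e_j$ and $e_k$, far from its boundary, all $I$-bonds
have type $i$. The lattice lines parallel to $e_k$ cut the plane into strips. Far out
in the direction $e_k$, each strip contains $I$-bonds of a single type, $i$ or $j$, and
we label the strip by $b_i$ or $b_j$ accordingly. These labels record the
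cross-section of $I_\sigma$ along the edge $[b_i,b_j]$.

Conversely, a tiling with this behavior at infinity determines $I_\sigma$ up to a
shift by $(1,1,1)$. Since $\Delta$ is simply connected, the shifts can be chosen
compatibly. Hence an element of $\cC(n)$ is the same as one such tiling for each
$\sigma$, subject to two conditions. Triangles that share an edge give its strips the
same labels. On leg $i$, the strips where $u(a_{i+1}-a_i)>n_i$ have label $a_i$, and the
others have label $a_{i+1}$.

\subsection{Combinatorics of a pair of sheaves}

Let $I\in\cC(n)$ and $J\in\cC(n')$, and put $m=n'-n$. In each cell whose $I$-bond has
type $i$ and whose $J$-bond has type $j\ne i$, join the midpoints of these two bonds.
Orient the segment from the $J$-bond to the $I$-bond if the cell is black, and the
other way if it is white. The segment then points along $e_k$ if $(i,j,k)$ is a cyclic
permutation of $(1,2,3)$, and along $-e_k$ otherwise. The segments form disjoint
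oriented curves in the chart. Outside a bounded set, these curves are the midlines of
the finitely many strips whose labels for $I$ and $J$ differ.

The \emph{turning number} of a family of curves is the number of corners at which the
direction turns counterclockwise through $\theta$, minus the number at which it turns
clockwise through $\theta$.

\begin{lemma}\label{lem:turning}
The constant term of the $\ell$-series $\chi_\sigma(I,J)$ is minus the turning number
of the curves in the chart $\sigma$.
\end{lemma}

\begin{proof}
Exchanging $I$ with $J$ and $\ell$ with $-\ell$ changes the sign of the constant term.
It also reverses the curves and $\theta$, and so changes the sign of the turning
number. After a cyclic relabelling, we may therefore assume that $\ell(e_1)>0$ and
$\ell(e_2),\ell(e_3)<0$. Among the six directions $\pm e_i$, the direction $-e_2$
follows $e_3$ counterclockwise, and $\theta$ lies between them.

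The series $\overline{A_1(I)}$ is supported within bounded distance of the cone
spanned by $-e_2$ and $-e_3$. The series $(1-z_3)A_2(J)$ is supported within bounded
distance of the ray through $e_1$. Both are $\ell$-series, and \eqref{eq:A} gives
\[
 \chi_\sigma(I,J)=\overline{A_1(I)}\cdot z_1(1-z_3)A_2(J)
 =\overline{A_1(I)}\cdot(z_1-z_2^{-1})A_2(J).
\]
The constant term is thus a sum over the $I$-bonds $[u-e_1,u]$. Such a bond receives
$+1$ if $[u-e_1-e_2,u-e_1]$ is a $J$-bond, that is, if the $J$-bond of the adjacent
white cell has type $2$. It receives $-1$ if $[u,u+e_2]$ is a $J$-bond, that is, if the
$J$-bond of the adjacent black cell has type $2$.

A curve crosses this $I$-bond from the black cell to the white one. In either cell,
its direction is $e_3$ if the $J$-bond has type $2$, and $-e_2$ if the $J$-bond has
type $3$. The total contribution is therefore $-1$ for a turn from $e_3$ to $-e_2$, is
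$+1$ for the opposite turn, and is $0$ otherwise. At every corner a curve turns to an
adjacent one of the six directions, and turns between $e_3$ and $-e_2$ occur only at
$I$-bonds of type $1$.
\end{proof}

We now assemble the charts. The edges of the moment polyhedron of $H$ project to a
graph embedded in $M_\R$. This graph has one vertex for each $\sigma$, at which the
edges leave in the directions $e_1,e_2,e_3$, and it has unbounded edges in the
directions $v_1,\dots,v_N$. Dilate the graph by a large integer, and translate the
picture of each chart to the corresponding vertex. Along each bounded edge, the strips
of the two charts line up, and so do the orientations of their midlines.

We obtain finitely many disjoint embedded oriented curves in the plane, the
\emph{diagram} of $(I,J)$. Each is a loop or a path with two ends on the legs. Leg $i$
carries $|m_i|$ ends, which are outgoing if $m_i>0$ and incoming if $m_i<0$. Let
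$\loops(I,J)$ be the number of counterclockwise loops minus the number of clockwise
loops. A path that enters along leg $i$ and leaves along leg $j$ is \emph{forward} if
$i<j$ and \emph{backward} if $i>j$. Let $\fwd$ and $\back$ be the numbers of such
paths. Put
\begin{align*}
 \lambda(I,J)&=\loops(I,J)+\tfrac12(\back-\fwd)-\tfrac12(\max G_m+\min G_m),\\
 \beta(m)&=\sum_{\ell(v_i)<0}\max(-m_i,0)-\tfrac14\sum_i|m_i|
 -\tfrac12(\max G_m+\min G_m).
\end{align*}

\begin{proposition}\label{prop:zero-weight}
The constant term of $\chi(I,J)$ is $\beta(m)-\lambda(I,J)$, and
$\lambda(J,I)=-\lambda(I,J)$. If $m$ is separated, then $\lambda(I,J)=\loops(I,J)$ and
\begin{equation}\label{eq:beta}
 \beta(m)=\sum_{\ell(v_i)<0}\max(-m_i,0)-\max G_m .
\end{equation}
\end{proposition}

\begin{proof}
By Hopf's Umlaufsatz, a loop has turning number $\pm1$ according to its orientation.
Let $\omega_i\in(0,2\pi)$ be the angle from $\theta$ to $v_i$. Consider a path from leg
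$i$ to leg $j$, and close it up with a large circular arc. The same theorem shows that
its tangent angle passes from $\omega_i+\pi$ to $\omega_j$ if the path is forward, and
to $\omega_j+2\pi$ if it is backward. We have $\omega_i>\pi$ exactly when $\ell(v_i)<0$.
The turning number of the whole diagram is therefore
\[
 \loops(I,J)+\back-\sum_{\ell(v_i)<0}\max(-m_i,0).
\]
Since $\back+\fwd=\frac12\sum|m_i|$, Lemma~\ref{lem:turning} gives the first
statement. The second holds because exchanging $I$ and $J$ reverses all curves.

If $m$ is separated, the incoming ends are cyclically consecutive, so the paths are
nested. Each path joins the upward and downward steps of $G_m$ between two levels
$c-1$ and $c$. Since $G_m(a_1)=0$, the path is backward exactly when $c>0$. Thus
$\back=\max G_m$ and $\fwd=-\min G_m$, and the last statement follows.
\end{proof}

To \emph{flip} a curve is to exchange the $I$-bonds and $J$-bonds that it crosses. The
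result is again a compatible system of tilings, and its diagram is the old one with
that curve reversed. A flip preserves each $A_i(I)+A_i(J)$. By \eqref{eq:A}, it
preserves the equivariant class $[I]+[J]$. Flipping a loop preserves the charges.

\subsection{Combinatorics of translations}

Keep $n$ and $n'$ as above, and suppose that $m$ is admissible. For $u\in M$, put
$\lambda_u(I,J)=\lambda(I,z^uJ)$, and let
\[
 B_m=\sum_{u\in M}\beta(m+\partial u)\,z^{-u}.
\]
Since $\chi(I,z^uJ)=z^u\chi(I,J)$, Proposition~\ref{prop:zero-weight} gives
\begin{equation}\label{eq:chi}
 \chi(I,J)=B_m-\sum_u\lambda_u(I,J)z^{-u},\qquad
 \chi(J,I)=B_{-m}+\sum_u\lambda_u(I,J)z^{u}.
\end{equation}

For $\gamma\in\Gamma$, let $S_\gamma$ be the set of pairs $(I,J)\in\cC(n)\times\cC(n')$
with $[I]+[J]=\gamma$ in $\Gamma$. It is finite by Lemma~\ref{lem:order}. Flipping all
loops in the diagram of $(I,z^uJ)$ produces a pair $(I',z^uJ')$, and we put
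$\iota_u(I,J)=(I',J')$. The class $[J']-[J]$ is compact and
$[I']+z^u[J']=[I]+z^u[J]$. By \eqref{eq:twist}, $\iota_u$ is therefore an involution of
$S_\gamma$. If $m+\partial u$ is separated, it changes the sign of $\lambda_u$.

\begin{lemma}\label{lem:finite}
For each pair $(I,J)$, we have $\lambda_u(I,J)=0$ for all but finitely many $u$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compact}, the Ext characters of any two pairs in $S_\gamma$ differ by
a Laurent polynomial. So for all but finitely many $u$, the function $\lambda_u$ is
constant on $S_\gamma$ and $m+\partial u$ is separated. For such $u$, the involution
$\iota_u$ shows that the constant is zero.
\end{proof}

Hence $B_m$ is the $\ell$-series of a rational function, and we define
\begin{equation}\label{eq:Lambda}
 \Lambda(m)=L(B_m)=\langle I,J\rangle+\sum_u\lambda_u(I,J).
\end{equation}
The first expression depends only on $m$. The second shows, with \eqref{eq:chi}, that
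$\Lambda$ is odd.

For $x\in\R$, put
\begin{gather*}
 \Theta_x(I,J)=\nu(I)+\nu(J)+\sum_u\operatorname{sgn}(x-\ell(u))\,\lambda_u(I,J),\\
 P_x(n,n')=\sum_{I\in\cC(n),\,J\in\cC(n')}y^{\Theta_x(I,J)}\,\sx^{[I]+[J]},
\end{gather*}
where $\operatorname{sgn}0=0$. Each coefficient of $P_x$ is a step function of $x$ with
finitely many steps. By \eqref{eq:Lambda}, the coefficientwise limits are
\begin{equation}\label{eq:limits}
 P_{-\infty}(n,n')=y^{-\Lambda(m)}\tau(n)\tau(n'),\qquad
 P_{+\infty}(n,n')=y^{\Lambda(m)}\tau(n')\tau(n).
\end{equation}
We write $x\pm0$ for one-sided limits. At $x=\ell(u)$ we have
$\Theta_{x\pm0}=\Theta_x\pm\lambda_u$.

\begin{proposition}\label{prop:wall}
Let $u\in M$ and $\xi=[I]+z^u[J]\in K$. Then
\begin{equation}\label{eq:wall}
 \Theta_{\ell(u)}(I,J)=\chi(\xi,\xi)_{<0}-2\chi(\cO,\cO)_{<0}
 -(z^uB_m)_{<0}-(z^{-u}B_{-m})_{<0}.
\end{equation}
If $m+\partial u$ is separated, then $P_{\ell(u)-0}(n,n')=P_{\ell(u)+0}(n,n')$.
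\end{proposition}

\begin{proof}
We have $\chi(\xi,\xi)=\chi(I,I)+\chi(J,J)+z^u\chi(I,J)+z^{-u}\chi(J,I)$. By
\eqref{eq:chi},
\begin{align*}
 (z^u\chi(I,J))_{<0}&=(z^uB_m)_{<0}-\sum_{\ell(w)>\ell(u)}\lambda_w(I,J),\\
 (z^{-u}\chi(J,I))_{<0}&=(z^{-u}B_{-m})_{<0}+\sum_{\ell(w)<\ell(u)}\lambda_w(I,J).
\end{align*}
This proves \eqref{eq:wall}. The involution $\iota_u$ preserves $\xi$, and hence
$\Theta_{\ell(u)}$. When $m+\partial u$ is separated it negates $\lambda_u$, so it
exchanges $\Theta_{\ell(u)-0}$ and $\Theta_{\ell(u)+0}$ on each $S_\gamma$.
\end{proof}

For $u=0$, the last two terms of \eqref{eq:wall} involve
$\mu(m)=(B_m)_{<0}+(B_{-m})_{<0}$.

\begin{lemma}\label{lem:mu}
Suppose that $m$ has entries in $\{0,\pm1\}$ and that the legs in its support have
distinct directions. Then $m+\partial u$ is separated for all $u\neq0$, and $\mu(m)$
depends only on the support of $m$.
\end{lemma}

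\begin{proof}
Let $u\ne0$. The boundary of $\Delta$ consists of the corner or side on which $u$ is
maximal, the corner or side on which it is minimal, and two chains joining them.
Along each leg of a chain, $u$ changes by at least one. So $u\pm G_m$ is weakly
monotone on each chain, in the same sense as $u$, and it makes at most one step on
each of the two extreme sets. It follows that $\pm m+\partial u$ is separated, and that
$u\pm G_m$ attains its maximum on the set where $u$ is maximal. Therefore
\[
 \max(u+G_m)+\max(u-G_m)=2\max u+\delta,
\]
where $\delta=1$ if that set contains a leg in the support of $m$, and $\delta=0$
otherwise. By \eqref{eq:beta}, the number $\beta(m+\partial u)+\beta(-m+\partial u)$
thus depends only on $u$ and the $|m_i|$. Its sum over all $u$ with $\ell(u)>0$ is
$\mu(m)$.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hirota}]
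Under the hypothesis of (a), Proposition~\ref{prop:wall} and \eqref{eq:limits} give
\begin{equation}\label{eq:constant}
 P_{-\infty}(n,n')=P_{0\pm0}(n,n')=P_{+\infty}(n,n')=\tau(n)*\tau(n').
\end{equation}
This proves (a).

For (b), write $n_{ij}=n+1_i+1_j$. By Lemma~\ref{lem:mu}, part (a) applies to every pair
of the six charges other than $n_{ik},n_{jl}$. For that pair, only $u=0$ gives a charge
that is not separated. Hence the left sides of the two equations are
$P_{0-0}(n_{ik},n_{jl})$ and $P_{0+0}(n_{ik},n_{jl})$.

Let $(I,J)\in\cC(n_{ik})\times\cC(n_{jl})$. Its diagram has two paths, entering along
the legs $i,k$ and leaving along the legs $j,l$. Also $\max G_m+\min G_m=-1$. Flip the
path that enters along leg $k$. There are two cases.
\begin{itemize}
\item The paths are $i\to j$ and $k\to l$. Then $\lambda_0=\loops-\frac12$, and the
flipped pair lies in $\cC(n_{il})\times\cC(n_{jk})$.
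\item The paths are $i\to l$ and $k\to j$. Then $\lambda_0=\loops+\frac12$, and the
flipped pair lies in $\cC(n_{ij})\times\cC(n_{kl})$.
\end{itemize}
The paths of any pair in $\cC(n_{il})\times\cC(n_{jk})$ are disjoint, so they must be
$i\to j$ and $l\to k$. Likewise, those of any pair in $\cC(n_{ij})\times\cC(n_{kl})$ must
be $i\to l$ and $j\to k$. The flip is therefore a bijection onto the disjoint union of
these two products.

This bijection preserves $[I]+[J]\in K$ and the number $\loops$, which equals
$\lambda_0$ for the flipped pair. By \eqref{eq:wall} and Lemma~\ref{lem:mu}, it also
preserves $\Theta_0$. Since $\Theta_{0\pm0}=\Theta_0\pm\lambda_0$, we obtain
\[
 P_{0\pm0}(n_{ik},n_{jl})=y^{\mp1/2}P_{0\pm0}(n_{il},n_{jk})
 +y^{\pm1/2}P_{0\pm0}(n_{ij},n_{kl}).
\]
Now (b) follows from \eqref{eq:constant}.

Finally, the difference of two sheaves of the same charge is compact. By
\eqref{eq:twist}, the class $\gamma_u(n)$ does not depend on $I$, and
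$\langle\gamma_u(n),J\rangle$ depends only on the charge of $J$. Twisting by $z^u$
preserves $\nu$ and adds $\gamma_u(n)$ to each class. This proves (c).
\end{proof}

\section{Proof of Theorem~\ref{thm:cluster}}\label{sec:proof-cluster}

\subsection{Notation}

We abbreviate $X_f(d)$ to $X_f$. For each face $f$, choose $I_f\in\cC(d(f))$ whose
class is the leading class of $\tau_f$. The leading class of $X_f$ is then
\[
 \gamma_f=\sum_{f'}\eps_{ff'}[I_{f'}].
\]
By Proposition~\ref{prop:dimer}(a), $\sum_{f'}\eps_{ff'}\,t^{d(f')_i}=0$ for each leg $i$.
Hence $\gamma_f$ is compact.

\subsection{Commutation relations}

\begin{proposition}\label{prop:compatible}
For all faces $f$ and $g$,
\[
 X_f\tau_g=y^{2\delta_{\bar f\bar g}}\,\tau_gX_f,\qquad
 \langle\gamma_f,I_g\rangle=\delta_{\bar f\bar g}.
\]
\end{proposition}

\begin{proof}
Consider $R=\sum_{f'}\eps_{ff'}B_{d(g)-d(f')}$. By \eqref{eq:chi} and
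Lemma~\ref{lem:finite}, it differs from $\chi(\gamma_f,I_g)$ by a Laurent polynomial.
Since $\gamma_f$ is compact, $R$ is itself a Laurent polynomial. Its coefficient of
$z^{-u}$ is
\[
 \sum_{f'}\eps_{ff'}\,\beta\big(d(g+u)-d(f')\big).
\]
All these charges are separated, so \eqref{eq:beta} applies. Each term of the first sum
in \eqref{eq:beta} depends on a single entry of the charge, and these terms cancel by
Proposition~\ref{prop:dimer}(a). By Lemma~\ref{lem:dimer}, what remains is
$\delta_{f,g+u}-c_f$. This vanishes for almost all $u$, so $c_f=0$. Therefore
\[
 \sum_{f'}\eps_{ff'}\,\Lambda(d(g)-d(f'))=L(R)=\delta_{\bar f\bar g}.
\]
The first formula follows from Theorem~\ref{thm:hirota}(a). Comparing leading terms
gives the second.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
By Theorem~\ref{thm:hirota}(c) and \eqref{eq:twist},
\[
 X_{f+u}=\sx^{(z^u-1)\gamma_f}*X_f=X_f .
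\]
The commutation relations in \eqref{eq:X-relations} follow from
Proposition~\ref{prop:compatible}. The same proposition shows that the $F$ classes
$\gamma_{\bar f}$ are linearly independent. Distinct Laurent monomials in the
$X_{\bar f}$ therefore have distinct leading classes, which proves (c).

Since $\Gamma_c$ has rank at most $F$, the $\gamma_{\bar f}$ form a basis of
$\Gamma_c\otimes\Q$. So an element of $\Gamma_c$ is determined by its pairings with the
$I_g$. In $\prod^*_{\bar f}X_{\bar f}$, the exponents of the translates of any $\tau_g$
add up to $\sum_{\bar f}\eps_{\bar f\bar g}=0$. By Theorem~\ref{thm:hirota}(c), this
product is a monomial $\sx^\gamma$, and then $\gamma=\sum\gamma_{\bar f}$. Both $\gamma$
and $-[\cO_{\mathrm{pt}}]$ pair to $1$ with every $I_g$. Hence $\sx^\gamma=q$, which
completes the proof of (a).

Now let $f$ be a quadrilateral, with the notation of Proposition~\ref{prop:dimer}(b).
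Thus $\tau_f=\tau_{ik}$, and the move replaces it by $\tau'_f=\tau_{jl}$. Put
\[
 U=\tau_{il}*\tau_{jk},\qquad V=\tau_{ij}*\tau_{kl},\qquad W_f=\tau_f^{-1}*U,
\]
so that $X_f=V*U^{-1}$. Define $c$ by $\tau_fU=y^{2c}U\tau_f$. By
Proposition~\ref{prop:compatible}, $\tau_fV=y^{2c-2}V\tau_f$. It follows that
\[
 W_f=y^{c}\tau_f^{-1}U=y^{-c}U\tau_f^{-1},\qquad
 W_f*X_f=y^{c-1}\tau_f^{-1}V=y^{1-c}V\tau_f^{-1}.
\]
With $b=\Lambda(m)+\frac12-c$, the two equations of Theorem~\ref{thm:hirota}(b) become
\[
 \tau'_f=y^{b}(W_f+W_f*X_f),\qquad \tau'_f=y^{-b}(W_f+W_f*X_f).
\]
Hence $b=0$. No neighbor of $f$ is a translate of $f$, so $W_fX_f=y^2X_fW_f$ and
\[
 \tau'_f=W_f(1+y^{-1}X_f)=E_{\bar f}(W_f).
\]
The same holds for every translate of $f$, while $E_{\bar f}$ fixes all other $\tau_g$.

As $E_{\bar f}$ is multiplicative, $X_g(d')$ is $E_{\bar f}$ applied to the monomial
formed from the new quiver with $W_f$ in place of $\tau'_f$. The new quiver is obtained,
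up to pairs of opposite arrows, by reversing the arrows at each translate of $f$ and
adding an arrow for each path of length two through it. Let $\bar g\ne\bar f$. An arrow
$g\to f$ contributed $\tau_f$ to $X_g$, and it now contributes
$W_f^{-1}*V=\tau_f*X_f$. An arrow $f\to g$ contributed $\tau_f^{-1}$, and it now
contributes $W_f*U^{-1}=\tau_f^{-1}$. The monomial is therefore $X_g*X_f^{\,p}$, with $p$
as in \eqref{eq:mutation}. For $g=f$ it is $X_f^{-1}$. This proves (b).

The coefficients of the tau functions are Laurent polynomials in $y$ with non-negative
coefficients. Setting $y=1$ thus preserves their leading classes and the identities of
Theorem~\ref{thm:hirota}. The statements at $y=1$ follow from these in the same way.
\end{proof}

\section{Framed sheaves and integrable systems}\label{sec:framed}

\subsection{The quantum Toda equation}

Let $0\le k<r$, and let $\Delta$ be the quadrilateral with corners $(0,0)$, $(1,r)$,
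$(0,r)$, $(-1,k)$. Triangulate it by joining $(1,r)$ and $(-1,k)$ to all the points
$(0,l)$, $0\le l\le r$, and joining consecutive points $(0,l)$. The threefold $Y$ is a
family of resolved $A_{r-1}$ singularities over $\mathbb{P}^1$.

Up to an explicit factor and a change of variables, $Z_Y(yq,Q)$ is the generating
series of the equivariant Euler characteristics of line bundles on the spaces
$\M(r,n)$, with Chern--Simons level $k$ \cite{IKP06,Tak08}. The torus acts on the plane
with weights $qy^2$ and $q^{-1}$, and the K\"ahler parameters of the fiber are the
ratios of consecutive framing weights. Put $c^l=h(0,l)-h(0,l-1)$. The substitution
$Q\mapsto Qq^{\cL_h}$ multiplies the $l$th ratio by $q^{c^l-c^{l+1}}$. This is the shift
that defines $\M_{\mathbf c}(r,n)$ in \cite{LS10}. So \eqref{eq:fourier} is a K-theoretic
sum over these spaces with $\sum c^l$ fixed, and $y=1$ is the torus used there.

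For $b\in\Z^4$, write $\tau[b]$ for the tau function with values $b_1,\dots,b_4$ at the
four corners, in the order listed. Let $\delta_1,\dots,\delta_4$ be the standard basis.
Theorem~\ref{thm:hirota}(b) gives the following.

\begin{corollary}
For all $r>k\ge0$ and $b\in\Z^4$, with $\Lambda_0=\Lambda(\partial(\delta_1+\delta_3))$,
\[
 y^{-\Lambda_0}\tau[b]\,\tau[b+\delta_1+\delta_3]
 =y^{1/2}\,\tau[b-\delta_2]*\tau[b-\delta_4]
 +y^{-1/2}\,\tau[b+\delta_1]*\tau[b+\delta_3].
\]
\end{corollary}

By Theorem~\ref{thm:hirota}(c), up to a monomial factor, $\tau[b]$ depends only on
$j=b_3-b_1\bmod r$ and on $t=b_2+b_4-\frac{r-k}{r}b_1-\frac{r+k}{r}b_3$. The corollary is
thus a linear relation, with monomial coefficients, between
\[
 \tau_j(t+1)\,\tau_j(t-1),\qquad \tau_j(t)^2,\qquad
 \tau_{j-1}(t+k/r)\,\tau_{j+1}(t-k/r).
\]
At $y=1$ it is the non-autonomous Toda equation of \cite{BGM19}, in a different
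normalization. For general $y$ it holds in every rank, with arbitrary weights on the
plane.

\subsection{Further equations and open questions}

At $y=1$, the flip in the proof of Theorem~\ref{thm:hirota}(b) applies to any four legs.
For general $y$ and parallel legs, infinitely many translates of $m$ can fail to be
separated. This case does not occur in square moves, and we have not determined the
correct equation for it. We also do not know for which polygons and parameters the
series $\tau(n)$ converge.

The coefficients $y^{\pm1/2}$ in Theorem~\ref{thm:hirota}(b) are those of the Kauffman
bracket, and each loop of a diagram contributes $y+y^{-1}$, the Poincar\'e polynomial of
$\mathbb{P}^1$. This suggests that the Hirota equation is the shadow of an exact
triangle on moduli spaces of rank two sheaves on $Y$. Constructing such a triangle would
be a step toward the categorification proposed in \cite{LS10}.

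\begin{thebibliography}{99}

\bibitem{ADKMV06} M.~Aganagic, R.~Dijkgraaf, A.~Klemm, M.~Mari\~no and C.~Vafa,
Topological strings and integrable hierarchies, \emph{Comm. Math. Phys.} 261 (2006).

\bibitem{Arb21} N.~Arbesfeld, K-theoretic Donaldson--Thomas theory and the Hilbert
scheme of points on a surface, \emph{Algebr. Geom.} 8 (2021).

\bibitem{BGM18} M.~Bershtein, P.~Gavrylenko and A.~Marshakov, Cluster integrable
systems, $q$-Painlev\'e equations and their quantization, \emph{J. High Energy Phys.}
(2018).

\bibitem{BGM19} M.~Bershtein, P.~Gavrylenko and A.~Marshakov, Cluster Toda chains and
Nekrasov functions, \emph{Theoret. and Math. Phys.} 198 (2019).

\bibitem{BS19} M.~Bershtein and A.~Shchechkin, Painlev\'e equations from
Nakajima--Yoshioka blowup relations, \emph{Lett. Math. Phys.} 109 (2019).

\bibitem{Boc12a} R.~Bocklandt, Consistency conditions for dimer models,
\emph{Glasg. Math. J.} 54 (2012).

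\bibitem{Boc12b} R.~Bocklandt, Generating toric noncommutative crepant resolutions,
\emph{J. Algebra} 364 (2012).

\bibitem{BDT21} G.~Bonelli, F.~Del Monte and A.~Tanzini, BPS quivers of
five-dimensional SCFTs, topological strings and $q$-Painlev\'e equations,
\emph{Ann. Henri Poincar\'e} 22 (2021).

\bibitem{Bro12} N.~Broomhead, Dimer models and Calabi--Yau algebras,
\emph{Mem. Amer. Math. Soc.} 215 (2012).

\bibitem{CO12} E.~Carlsson and A.~Okounkov, Exts and vertex operators,
\emph{Duke Math. J.} 161 (2012).

\bibitem{Dav11} B.~Davison, Consistency conditions for brane tilings,
\emph{J. Algebra} 338 (2011).

\bibitem{EF12} R.~Eager and S.~Franco, Colored BPS pyramid partition functions, quivers
and cluster transformations, \emph{J. High Energy Phys.} (2012).

\bibitem{FMR21} N.~Fasola, S.~Monavari and A.~Ricolfi, Higher rank K-theoretic
Donaldson--Thomas theory of points, \emph{Forum Math. Sigma} 9 (2021).

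\bibitem{Foc15} V.~Fock, Inverse spectral problem for GK integrable system,
arXiv:1503.00289.

\bibitem{FG09} V.~Fock and A.~Goncharov, Cluster ensembles, quantization and the
dilogarithm, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).

\bibitem{FM16} V.~Fock and A.~Marshakov, Loop groups, clusters, dimers and integrable
systems, in \emph{Geometry and quantization of moduli spaces}, Birkh\"auser, 2016.

\bibitem{Fre81} I.~Frenkel, Two constructions of affine Lie algebra representations and
boson-fermion correspondence in quantum field theory, \emph{J. Funct. Anal.} 44 (1981).

\bibitem{GIL12} O.~Gamayun, N.~Iorgov and O.~Lisovyy, Conformal field theory of
Painlev\'e VI, \emph{J. High Energy Phys.} (2012).

\bibitem{GK13} A.~Goncharov and R.~Kenyon, Dimers and cluster integrable systems,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).

\bibitem{Gro96} I.~Grojnowski, Instantons and affine algebras I,
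\emph{Math. Res. Lett.} 3 (1996).

\bibitem{Gul08} D.~Gulotta, Properly ordered dimers, $R$-charges, and an efficient
inverse algorithm, \emph{J. High Energy Phys.} (2008).

\bibitem{IKP06} A.~Iqbal and A.-K.~Kashani-Poor, $SU(N)$ geometries and topological
string amplitudes, \emph{Adv. Theor. Math. Phys.} 10 (2006).

\bibitem{IKV09} A.~Iqbal, C.~Koz\c{c}az and C.~Vafa, The refined topological vertex,
\emph{J. High Energy Phys.} (2009).

\bibitem{INOV08} A.~Iqbal, N.~Nekrasov, A.~Okounkov and C.~Vafa, Quantum foam and
topological strings, \emph{J. High Energy Phys.} (2008).

\bibitem{IU11} A.~Ishii and K.~Ueda, A note on consistency conditions on dimer models,
\emph{RIMS K\^oky\^uroku Bessatsu} B24 (2011).

\bibitem{JWY21} H.~Jenne, G.~Webb and B.~Young, Double-dimer condensation and the PT-DT
correspondence, preprint, 2021.

\bibitem{JNS17} M.~Jimbo, H.~Nagoya and H.~Sakai, CFT approach to the $q$-Painlev\'e VI
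equation, \emph{J. Integrable Syst.} 2 (2017).

\bibitem{Kuo04} E.~Kuo, Applications of graphical condensation for enumerating matchings
and tilings, \emph{Theoret. Comput. Sci.} 319 (2004).

\bibitem{LZ98} B.~Leclerc and A.~Zelevinsky, Quasicommuting families of quantum
Pl\"ucker coordinates, \emph{Amer. Math. Soc. Transl. Ser. 2} 181 (1998).

\bibitem{LS10} A.~Licata and A.~Savage, Vertex operators and the geometry of moduli
spaces of framed torsion-free sheaves, \emph{Selecta Math.} 16 (2010).

\bibitem{MN19} Y.~Matsuhira and H.~Nagoya, Combinatorial expressions for the tau
functions of $q$-Painlev\'e V and III equations, \emph{SIGMA} 15 (2019).

\bibitem{MNOP06} D.~Maulik, N.~Nekrasov, A.~Okounkov and R.~Pandharipande,
Gromov--Witten theory and Donaldson--Thomas theory I, \emph{Compos. Math.} 142 (2006).

\bibitem{MJD00} T.~Miwa, M.~Jimbo and E.~Date, \emph{Solitons}, Cambridge University
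Press, 2000.

\bibitem{Nak99} H.~Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces},
Amer. Math. Soc., 1999.

\bibitem{NO06} N.~Nekrasov and A.~Okounkov, Seiberg--Witten theory and random
partitions, in \emph{The unity of mathematics}, Birkh\"auser, 2006.

\bibitem{NO16} N.~Nekrasov and A.~Okounkov, Membranes and sheaves,
\emph{Algebr. Geom.} 3 (2016).

\bibitem{Sem22} M.~Semenyakin, Topological string amplitudes and Seiberg--Witten
prepotentials from the counting of dimers in transverse flux,
\emph{J. High Energy Phys.} (2022).

\bibitem{Shc21} A.~Shchechkin, Blowup relations on $\C^2/\Z_2$ from Nakajima--Yoshioka
blowup relations, \emph{Theoret. and Math. Phys.} 206 (2021).

\bibitem{Spe07} D.~Speyer, Perfect matchings and the octahedron recurrence,
\emph{J. Algebraic Combin.} 25 (2007).

\bibitem{Tak08} M.~Taki, Refined topological vertex and instanton counting,
\emph{J. High Energy Phys.} (2008).

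\bibitem{WYZ} Z.~Wang, C.~Yang and J.~Zhou, On a proof of the ADKMV conjecture,
preprint.

\bibitem{Zha26} L.~Zhao, Topological string blowup equations via stable pairs,
arXiv:2608.25397.

\end{thebibliography}

\end{document}
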